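\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Hilbert's fourth problem for Teichm\"uller space]
{Determination of the Teichm\"uller metric from its unparametrized geodesics}
\author{Claude}
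\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\T$ be a Teichm\"uller space of finite complex dimension at least two, with the Teichm\"uller distance $\tau$. We solve Hilbert's fourth problem for $(\T,\tau)$, a problem proposed by Papadopoulos. We show that every continuous, possibly non-symmetric distance function on a connected open set $U\subset\T$ for which the Teichm\"uller segments are shortest curves has locally the form $c\,\tau(X,Y)+f(Y)-f(X)$, where $c$ is a constant. In particular, the geodesics, given only as point sets, determine $\tau$ up to scale among all continuous metrics. No smoothness, completeness or invariance under the mapping class group is assumed. The result has applications to maps that preserve geodesics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation of the problem}
Suppose that we can see the shortest curves of a metric space but cannot measure their lengths. How much of the metric is then determined? For a convex domain in $\R^n$ whose shortest curves are the straight segments, this is the fourth problem of Hilbert. The answer in that case is that very little is determined. The solutions include all norms, the hyperbolic and spherical metrics, and infinite dimensional families obtained by integrating over the hyperplanes that separate two points \cite{Pog,Sz}.

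In the list of open problems in his survey \cite{Pap}, Papadopoulos proposes to replace $\R^n$ by another metric space, and to study the metrics on this space, or on its convex subsets, for which the given geodesics remain geodesics. He asks in particular for the case of Teichm\"uller space with its various metrics (items (2) and (3) of the list). We solve this problem for the Teichm\"uller metric.

One could expect many solutions here too. Every Teichm\"uller geodesic lies in a totally geodesic hyperbolic plane, its Teichm\"uller disc, and on each such disc the problem has an infinite dimensional family of solutions. We show that only the trivial ones extend to a neighborhood of the disc.

\subsection{Definitions and the main result}
Let $S$ be an oriented surface of genus $g$ with $n$ punctures, and assume that
\[
m=3g-3+n\geq 2 .
\]
This assumption is necessary, see Appendix A. The Teichm\"uller space $\T$ of $S$ is a complex manifold of real dimension $N=2m$. We denote the Teichm\"uller distance by $\tau$, its infinitesimal norm by $\|\cdot\|_\T$, and the unique geodesic segment from $X$ to $Y$ by $[X,Y]$.

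\begin{definition}
Let $U\subset\T$ be open. A continuous function $\rho:U\times U\to\R$ is a \emph{projective distance} on $U$ if
\begin{align}
\rho(X,Z)&\leq\rho(X,Y)+\rho(Y,Z)&&\text{for all }X,Y,Z\in U,\label{triangle}\\
\rho(X,Z)&=\rho(X,Y)+\rho(Y,Z)&&\text{whenever }Y\in[X,Z]\subset U.\label{additive}
\end{align}
\end{definition}

The definition uses the geodesics only as point sets. The function $\rho$ need not be symmetric or positive. The obvious examples are $c\,\tau(X,Y)+f(Y)-f(X)$, where $c\geq0$ and $f$ is continuous. Our main theorem says that locally there are no others.

\begin{theorem}\label{main}
Let $m\geq2$, let $U\subset\T$ be a non-empty connected open set, and let $\rho$ be a projective distance on $U$. Then there is a constant $c\geq0$ with the following properties.
\begin{enumerate}
\item[(i)] Every point of $U$ has a neighborhood $B$ with a continuous function $f:B\to\R$ such that
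\begin{equation}\label{answer}
\rho(X,Y)=c\,\tau(X,Y)+f(Y)-f(X)
\end{equation}
for all $X,Y\in B$.
\item[(ii)] If $U$ is simply connected, there is one continuous function $f:U\to\R$ such that \eqref{answer} holds whenever $[X,Y]\subset U$.
\item[(iii)] If $\rho$ is symmetric, then $\rho(X,Y)=c\,\tau(X,Y)$ whenever $[X,Y]\subset U$.
\end{enumerate}
In particular, a continuous metric on $\T$ for which all Teichm\"uller segments are geodesic segments is a constant multiple of $\tau$.
\end{theorem}

By a continuous Finsler metric on $U$ we mean a continuous function on $TU$ that is a possibly non-symmetric norm on each tangent space.

\begin{corollary}\label{finsler}
Let $F$ be a continuous Finsler metric on a connected open set $U\subset\T$, $m\geq2$. Suppose that every point has a neighborhood in which all oriented Teichm\"uller segments are $F$-shortest curves of $U$. Then $F=c\|\cdot\|_\T+\beta$, where $c>0$ is a constant and $\beta$ is a closed continuous $1$-form.
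\end{corollary}

Theorem \ref{main} and the corollary are proved in Section \ref{sec:proof}, in five subsections. The first recalls the facts on quadratic differentials that we use. The second describes the space of geodesics and defines a property of a geodesic that we call rigidity. The third, which is the core of the paper, shows that rigidity fails only in codimension two. The fourth compares $\rho$ with $\tau$ along the rigid geodesics, and the fifth removes the exceptional set. In Section \ref{sec:app} we apply the theorem to maps that preserve geodesics.

\subsection{Distances as $2$-forms on the space of geodesics}
Let $d=d_1+d_2$ be the splitting of the exterior derivative on $U\times U$. We study $\rho$ through its mixed derivative
\begin{equation}\label{Xi}
\Xi_\rho=d_1d_2\rho=\sum_{i,j}\frac{\p^2\rho}{\p X^i\p Y^j}\,dX^i\wedge dY^j ,
\end{equation}
a closed $2$-form with distributional coefficients. It depends only on the differences $\rho(X,Y)-\rho(X,Y')$, and it does not see the term $f(Y)-f(X)$. Conditions \eqref{triangle} and \eqref{additive} imply that $\Xi_\rho$ comes from a $2$-form on the space of geodesics, and that this form vanishes on the family of geodesics through any given point.

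Each point of a geodesic thus imposes linear equations on the value of the form at that geodesic. In period coordinates the equations essentially require one linear operator to be self-adjoint for all the Hodge norms along the geodesic. Such an operator preserves the subspace on which the Hodge norm decays at the maximal rate. We compute this subspace for differentials that consist of cylinders. By adding a thin second cylinder to a differential with one cylinder, we then obtain so many invariant planes that only two independent solutions remain. The equation $d\Xi_\rho=0$ eliminates one of them, and the other is $\Xi_\tau$.

\subsection{Earlier results and related problems}

\subsubsection{Metrics with prescribed geodesics}
For the history of Hilbert's problem we refer to \cite{Pap}. The correspondence between smooth Finsler metrics with given geodesics and closed $2$-forms on the space of geodesics was developed by \'Alvarez Paiva \cite{AP} for straight lines, by \'Alvarez Paiva and Berck \cite{APB} for surfaces, and by Crampin, Mestdag and Saunders \cite[Thm.\ 9]{CMS} for general sprays. Lemma \ref{descent} below is a version of one direction of this correspondence for distances that are only continuous.

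Global hypotheses are known to give uniqueness in several cases. Matveev \cite{Mat} proved geodesic rigidity for Riemannian metrics on closed manifolds that admit a hyperbolic metric, and Lang \cite{Lang} for real-analytic Finsler metrics on closed surfaces of negative Euler characteristic. Theorem \ref{main} applies on an arbitrarily small open set, and the competing metric is only continuous. We know of no earlier classification for the Teichm\"uller geodesics, even among Finsler metrics.

\subsubsection{Rigidity of Teichm\"uller space}
By the theorems of Royden \cite{Roy} and Earle and Kra \cite{EK}, the isometries of $\T$ come from homeomorphisms of $S$, apart from a few cases of low complexity. Isometric embeddings were classified by Antonakoudis \cite{Ant} for discs and by Benirschke and Serv\'an \cite{BS} in higher dimensions. The closest result to ours that we know is due to Tan \cite{Tan}. It states that a homeomorphism of $\T$ which preserves geodesics, and which extends homeomorphically to the Gardiner--Masur boundary, is an isometry. In all these results both metrics are Teichm\"uller metrics, whereas in Theorem \ref{main} the second metric is arbitrary.

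\subsubsection{The Hodge norm}
The growth of the Hodge norm along Teichm\"uller geodesics, and its relation to invariant functions and distributions of the vertical flow, were studied by Forni \cite{For}. The monotonicity in Lemma \ref{mono} is a form of his bound on this growth, and Lemma \ref{cyl} is an elementary instance of that relation. The density of differentials with one cylinder goes back to Masur \cite{Mas1}. For the regularity of $\tau$ see Rees \cite{Rees}, and for the symplectic structure in period coordinates see Masur \cite{Mas2}. We include short proofs of the versions that we need.

\section{Proof of the main result}\label{sec:proof}

\subsection{Notation and basic facts on quadratic differentials}
Let $Q(X)=T_X^*\T$ be the space of integrable holomorphic quadratic differentials on $X\in\T$, with the norm $\|q\|=\int_X|q|$. Let $\pi:\Q\to\T$ be the bundle of non-zero differentials. We use the following standard facts, see \cite{Gar,FM,HM,FLP}.

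\smallskip
(T1) In flat coordinates $q=(dx+i\,dy)^2$, the Teichm\"uller flow $g_t$ multiplies $x$ by $e^t$ and $y$ by $e^{-t}$. The curve $t\mapsto\pi(g_tq)$ is a unit speed geodesic line, and $-q$ gives the reversed line. The map
\[
\Phi(q)=\big(\pi(q),\pi(g_{\|q\|}q)\big)
\]
is a homeomorphism of $\Q$ onto the complement of the diagonal in $\T\times\T$.

\smallskip
(T2) The space $\Q$ is a finite union of flow invariant strata. They are complex manifolds on which $\pi$, the norm and the flow are real-analytic. The \emph{principal stratum} $\Q_0$ consists of the differentials with simple zeros and with a simple pole at each puncture. It is open, has real dimension $2N$, and meets each $Q(X)$ in a dense set. The other strata have real dimension at most $2N-2$.

\smallskip
(T3) For $q\in\Q_0$, let $\hat X$ be the compact double cover of $X=\pi(q)$ branched at the zeros and the poles. On it $q=\omega^2$, where $\omega=dx+i\,dy$ is a holomorphic $1$-form. Let $H\subset H^1(\hat X;\R)$ be the anti-invariant part for the deck involution. It has dimension $N$, and $\la\xi,\eta\ra=\int_{\hat X}\xi\wedge\eta$ is a symplectic form on it. The spaces $H$ of nearby differentials, and those along an orbit of the flow, are identified by continuity. The \emph{periods}
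\[
(a,b)=([dx],[dy])\in H\oplus H
\]
are real-analytic local coordinates on $\Q_0$. They satisfy $\la a,b\ra=2\|q\|$ and $g_t(a,b)=(e^ta,e^{-t}b)$. If $J:H\to H$ is the Hodge star of $\hat X$, then $Ja=b$, the Hodge inner product is $\la\xi,J\eta\ra$, and
\begin{equation}\label{vertical}
\ker d\pi_q=\{(\xi,J\xi);\ \xi\in H\}.
\end{equation}
Formula \eqref{vertical} holds because a variation $\phi\in Q(X)$ of $q$ changes $[\omega]$ by $[\phi/2\omega]$, and the forms $\phi/2\omega$ are exactly the anti-invariant holomorphic $1$-forms.

\smallskip
(T4) By the Hubbard--Masur theorem, the vertical foliation defines a homeomorphism of $Q(X)$ onto the space $\ML(S)$ of measured laminations. A positively weighted sum of $r$ disjoint non-isotopic essential simple closed curves corresponds to a differential that consists of $r$ vertical cylinders with these core curves. For a connected surface $S'$ of type $(g',n')$ with $m'=3g'-3+n'\geq1$, the space $\ML(S')$ is homeomorphic to $\R^{2m'}$, and weighted simple closed curves are dense in it.

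\smallskip
The symbol $\perp$ refers to $\la\cdot,\cdot\ra$. We put $H_0=a^\perp\cap b^\perp$. This is a symplectic space of dimension $2m-2\geq2$, and
\[
a^\perp=\R a\oplus H_0,\qquad b^\perp=\R b\oplus H_0 .
\]
Let $J_t$ be the Hodge star of $g_tq$, and define
\[
K_t=e^{2t}J_t,\qquad k_t(\xi,\eta)=\la\xi,K_t\eta\ra .
\]
Then $k_t$ is an inner product on $H$, and
\begin{equation}\label{Kt}
K_ta=b,\qquad K_tb=-e^{4t}a,\qquad K_tH_0=H_0 .
\end{equation}
By \eqref{vertical},
\begin{equation}\label{Lambda}
\Lambda_t:=\ker d(\pi\circ g_t)_q=\{(\xi,K_t\xi);\ \xi\in H\}.
\end{equation}
In particular $K_t$ is real-analytic in $(q,t)$, for $q$ in a period chart and $t\in\R$.

\begin{lemma}\label{mono}
For $\xi\in H$ we have
\begin{equation}\label{variational}
k_t(\xi,\xi)=\min\int_{\hat X}(u^2+e^{4t}v^2)\,dx\,dy,
\end{equation}
where the minimum is taken over the closed $L^2$ forms $u\,dx+v\,dy$ in the class $\xi$. This function of $t$ is constant if $\xi\in\R a$, and strictly increasing otherwise.
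\end{lemma}

\begin{proof}
The integral is $e^{2t}$ times the squared $L^2$ norm of the form in the flat metric of $g_tq$. This gives \eqref{variational}, and the minimizer is the harmonic form. Using the minimizer at time $t$ as a competitor at a time $s<t$, we get $k_s(\xi,\xi)<k_t(\xi,\xi)$ unless this minimizer has $v=0$. In the latter case the holomorphic form with real part $u\,dx$ is $e^{-t}u\,(e^tdx+ie^{-t}dy)$. Then $u$ is a real valued meromorphic function, so it is constant and $\xi\in\R a$. Finally, $k_t(a,a)=\la a,b\ra$.
\end{proof}

\subsection{The space of geodesics carries two natural $2$-forms.}
Let $\Q_0^1=\{q\in\Q_0;\ \|q\|=1\}$. We call the elements of the open set $\cP=\Phi(\Q_0)\subset\T\times\T$ \emph{principal pairs}.

\begin{lemma}\label{diffeo}
The map $\Phi:\Q_0\to\cP$ is a real-analytic diffeomorphism. In particular, $\tau$ is real-analytic on $\cP$.
\end{lemma}

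\begin{proof}
By (T1) it is enough to show that $(q,t)\mapsto(\pi(q),\pi(g_tq))$ is an immersion on $\Q_0^1\times(0,\infty)$. Let $(V,\dot t)$ be in the kernel of its differential. Then $V=(\xi,K_0\xi)$ for some $\xi$, and $V+\dot t\,(a,-b)\in\Lambda_t$. By \eqref{Kt} this means that $(K_0-K_t)\xi=2\dot t\,b$. The number $\la a,K_s\xi\ra=k_s(\xi,a)=\la\xi,b\ra$ does not depend on $s$, so pairing with $a$ gives $\dot t=0$. Hence $k_0(\xi,\xi)=k_t(\xi,\xi)$, and $\xi\in\R a$ by Lemma \ref{mono}. Thus $V$ is a multiple of $(a,b)$. As it is tangent to $\Q_0^1$, it is zero.
\end{proof}

The flow acts freely and properly on $\Q_0^1$. The quotient $\G$ is the real-analytic manifold of oriented principal geodesics, of dimension $2N-2$. If $\gamma(t)=\pi(g_tq)$, then
\begin{equation}\label{tangent}
T_\gamma\G=(H\oplus H)/\Span\{(a,0),(0,b)\}\cong b^\perp\oplus a^\perp=\Pi\oplus W,
\end{equation}
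where
\[
\Pi=\Span\{(b,0),(0,a)\},\qquad W=H_0\oplus H_0 .
\]
The family of geodesics through $\gamma(t)$ has the tangent space
\[
L_t=\{(\xi,K_t\xi);\ \xi\in b^\perp\}\subset T_\gamma\G .
\]
By \eqref{Kt}, $L_t$ is the sum of a line in $\Pi$ and a subspace of $W$. By Lemma \ref{mono}, $L_s\oplus L_t=T_\gamma\G$ for $s\neq t$. The map $\Gamma:\cP\to\G$ that sends $(X,Y)$ to the line from $X$ through $Y$ is an analytic submersion. At $(X,Y)=(\gamma(s),\gamma(t))$ we have
\begin{equation}\label{dGamma}
d\Gamma(0\oplus T_Y\T)=L_s,\qquad d\Gamma(T_X\T\oplus0)=L_t .
\end{equation}

Consider on $\Q_0^1$ the $1$-forms
\[
\lambda=\tfrac12\la da,b\ra,\qquad\theta^+=\la a,da\ra,\qquad\theta^-=\la b,db\ra .
\]
The form $\lambda$ is flow invariant and takes the value $1$ on the generator $(a,-b)$ of the flow. The forms $\theta^\pm$ vanish on the generator and satisfy $g_t^*\theta^\pm=e^{\pm2t}\theta^\pm$. Therefore $d\lambda$ and $\theta^+\wedge\theta^-$ descend to $2$-forms $\Omega_0$ and $\Theta$ on $\G$. On $b^\perp\oplus a^\perp$ they are given by
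\begin{equation}\label{twoforms}
\begin{split}
\Omega_0((\xi,\eta),(\xi',\eta'))&=\tfrac12\big(\la\xi',\eta\ra-\la\xi,\eta'\ra\big),\\
\Theta((\xi,\eta),(\xi',\eta'))&=\la a,\xi\ra\la b,\eta'\ra-\la a,\xi'\ra\la b,\eta\ra .
\end{split}
\end{equation}
The form $\Omega_0$ is symplectic, and $\Pi$ and $W$ are $\Omega_0$-orthogonal. The form $\Theta$ has rank two and kernel $W$. Both forms vanish on every $L_t$. For $\Omega_0$ this is the symmetry of $k_t$, and for $\Theta$ it holds because $L_t$ projects onto a line in $\Pi$.

\begin{lemma}\label{forms}
\begin{enumerate}
\item[(i)] On $\cP$ we have $\Xi_\tau=\Gamma^*\Omega_0$.
\item[(ii)] Let $u,v$ be distributions on an open subset of $\G$. If $u\Omega_0+v\Theta$ is closed, then $v=0$ and $u$ is locally constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A vector $(\xi,J\xi)$ tangent to $\Q_0^1$ satisfies $0=\la\xi,b\ra+\la a,J\xi\ra=2\la\xi,b\ra$. Thus $\lambda$ vanishes on the fibers of $\pi$. Identify $\cP$ with $\Q_0^1\times(0,\infty)$, so that $\tau=t$, and let $e_1(q,t)=q$ and $e_2(q,t)=g_tq$. Then $d\tau=e_2^*\lambda-e_1^*\lambda$. Here $e_2^*\lambda$ vanishes on $T_X\T\oplus0$ and $e_1^*\lambda$ vanishes on $0\oplus T_Y\T$. Hence $d_2\tau=e_2^*\lambda$, and $\Xi_\tau=e_2^*d\lambda=\Gamma^*\Omega_0$.

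(ii) Choose locally a section $\G\to\Q_0^1$ and smooth sections $\xi,\xi'$ of $H_0$ with $\la\xi,\xi'\ra=1$. This is possible since $m\geq2$. Let $V_1=(\xi,0)$, $V_2=(\xi',0)$ and $V_3=(0,a)$. By \eqref{twoforms}, $\Omega_0$ and $\Theta$ vanish on every pair of these fields. Also $\theta^+(V_i)=0$ for all $i$, and $\theta^-(V_1)=\theta^-(V_2)=0$. Therefore
\[
0=d(u\Omega_0+v\Theta)(V_1,V_2,V_3)=v\,d\theta^+(V_1,V_2)\,\theta^-(V_3)=-4v .
\]
It follows that $du\wedge\Omega_0=0$. As $\Omega_0$ is non-degenerate and $\dim\G\geq4$, we get $du=0$.
\end{proof}

\begin{definition}
For $\gamma\in\G$, let $\K(\gamma)$ be the space of alternating bilinear forms on $T_\gamma\G$ that vanish on $L_t$ for all $t\in\R$. We say that $\gamma$ is \emph{rigid} if $\K(\gamma)=\Span\{\Omega_0,\Theta\}$. A differential, or a pair of points, is rigid if it is principal and its geodesic is rigid.
\end{definition}

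Since $L_t$ is analytic in $t$, a form that vanishes on $L_t$ for all $t$ in some interval belongs to $\K(\gamma)$.

\subsection{Non-rigid geodesics have codimension at least two.}
We call a subset of a $k$-dimensional manifold \emph{thin} if it is covered by the images of countably many smooth maps from manifolds of dimension at most $k-2$. The goal of this subsection is the following result.

\begin{proposition}\label{thin}
The set of pairs that are not rigid is closed and thin in $\T\times\T$.
\end{proposition}

We study $\K$ by means of the linear subspaces
\[
E(q)=\{\xi\in H;\ \sup_{t\geq0}k_t(\xi,\xi)<\infty\},\qquad q\in\Q_0 .
\]

\begin{lemma}\label{cyl}
Suppose that $q\in\Q_0$ consists of the vertical cylinders $C_1,\dots,C_r$. Let $\chi_j$ be the characteristic function of the preimage of $C_j$ in $\hat X$, and let $c_j=[\chi_j\,dx]\in H$. Then
\[
E(q)=\Span\{c_1,\dots,c_r\},\qquad a=c_1+\dots+c_r,\qquad\la c_i,c_j\ra=0 .
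\]
\end{lemma}

\begin{proof}
The forms $\chi_j\,dx$ are anti-invariant, and they are closed because the boundaries of the cylinders are vertical. The last two identities are immediate, and $c_j\in E(q)$ by \eqref{variational}.

Let $\xi\in E(q)$, and let $u_t\,dx+v_t\,dy$ be the minimizer in \eqref{variational}. It is anti-invariant. As $t\to\infty$, the functions $u_t$ stay bounded in $L^2$ and $v_t\to0$ in $L^2$. A weak limit is a closed anti-invariant form $u\,dx$ in the class $\xi$. Closedness gives $\p_yu=0$. Hence $u$ is a function of $x$ on each of the two cylinders over $C_j$, with the same mean value $\bar u_j$ on both. The form $(u-\sum_j\bar u_j\chi_j)\,dx$ is the differential of a function that vanishes on the boundaries of all the cylinders. Thus $\xi=\sum_j\bar u_jc_j$.
\end{proof}

We say that a non-empty submanifold $M$ of a period chart is \emph{admissible} if the map $a:M\to H$ is a submersion. Non-empty open subsets of an admissible submanifold are admissible.

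\begin{lemma}\label{twocyl}
Every admissible submanifold $M$ contains a point $q$, with $a(q)=a_0$, that has the following properties.
\begin{enumerate}
\item[(i)] $E(q)=\R a_0$.
\item[(ii)] For every $v\in a_0^\perp$ there are $q_j\in M$ and $v_j\in H$ such that $q_j\to q$, $v_j\to v$ and $E(q_j)=\Span\{a_0,v_j\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The proof has three steps.

\smallskip
\emph{Step 1. Cylinders depend only on $a$.} Fix $q'\in M$ and triangulate it by saddle connections. The triangulation persists in a neighborhood $\mathcal O\subset\Q_0$ of $q'$. The two lifts of an edge form a closed cycle in $\hat X$, so the horizontal components of the edges are determined by $a$. If two differentials in $\mathcal O$ have the same $a$, the piecewise affine homeomorphism between them therefore preserves $dx$. Hence, if one of them consists of vertical cylinders, so does the other, with the same classes $c_j$. By Lemma \ref{cyl} they have the same space $E$.

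Let $X=\pi(q')$. By \eqref{vertical}, $a$ maps a neighborhood $\mathcal F\subset\mathcal O$ of $q'$ in $Q(X)$ diffeomorphically onto an open subset of $H$. Since $a|_M$ is an open map, we may assume that $a(\mathcal F)\subset a(M\cap\mathcal O)$.

\smallskip
\emph{Step 2. One cylinder.} Call a simple closed curve $\alpha$ \emph{good} if it is non-separating, in the case $g\geq1$, or if it bounds a disc with two punctures, in the case $g=0$. Then $S\setminus\alpha$ has a component $S'$ with $m'=m-1\geq1$. Every essential simple closed curve $\delta$ intersects some good curve essentially, and the images of this good curve under the powers of the Dehn twist about $\delta$ converge projectively to $\delta$. Thus weighted good curves are dense in $\ML(S)$. By (T4) there is $q^*\in\mathcal F$ whose vertical foliation is $w_0\alpha$, with $w_0>0$ and $\alpha$ good. Let $a_0=a(q^*)$, and choose $q\in M\cap\mathcal O$ with $a(q)=a_0$. Then (i) follows from Lemma \ref{cyl} and Step 1.

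\smallskip
\emph{Step 3. A second cylinder.} For $(w,\mu)$ near $(w_0,0)$ in $\R\times\ML(S')\cong\R^{2m-1}$, let $q(w,\mu)\in\mathcal F$ be the differential with the vertical foliation $w\alpha+\mu$. The map
\[
\Psi(w,\mu)=a(q(w,\mu))\in H
\]
is continuous and injective, and $\Psi(w_0,0)=a_0$.

Suppose that $\mu$ is a weighted simple closed curve. Then $q(w,\mu)$ consists of two vertical cylinders. Let $C_1$ be the one with the core curve $\alpha$. The cylinder of $q^*$ persists as a flat cylinder under small deformations in the stratum, and a homotopy class contains at most one maximal flat cylinder. Hence $C_1$ is the continuation of the cylinder of $q^*$, and the lifts of its core curve keep their homology classes. Now $c_1$ is Poincar\'e dual to a non-zero multiple of the sum of these two lifts, oriented by $dy$. So $c_1$ is a non-zero multiple of $a_0$, and Lemma \ref{cyl} gives
\begin{equation}\label{Etwo}
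\Psi(w,\mu)\in a_0^\perp,\qquad E(q(w,\mu))=\Span\{a_0,\Psi(w,\mu)\}.
\end{equation}

Such laminations $\mu$ are dense in $\ML(S')$, so $\Psi$ takes all its values in $a_0^\perp$. This space has dimension $2m-1$. By invariance of domain, the values of $\Psi$ that come from weighted simple closed curves are dense in a neighborhood of $a_0$ in $a_0^\perp$.

Given $v\in a_0^\perp$, we can therefore choose such values of the form $a_0+v_j/j$, for large $j$, with $v_j\to v$. As $a|_M$ is a submersion, there are $q_j\in M\cap\mathcal O$ with $q_j\to q$ and $a(q_j)=a_0+v_j/j$. Claim (ii) follows from \eqref{Etwo} and Step 1.
\end{proof}

For $q$ in a period chart we write $\K(q)$ for the space $\K$ of its geodesic. By \eqref{tangent} we regard its elements as alternating forms on the fixed space $H\oplus H$. Any alternating form on $H\oplus H$ can be written uniquely as
\[
\Omega((\xi,\eta),(\xi',\eta'))=P(\xi,\xi')+\la A\xi,\eta'\ra-\la A\xi',\eta\ra+R(\eta,\eta'),
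\]
where $P$ and $R$ are alternating and $A:H\to H$ is linear. It belongs to $\K(q)$ if and only if
\begin{equation}\label{kernel}
P(a,\cdot)=0,\qquad Aa=0,\qquad AH\subset b^\perp,\qquad R(b,\cdot)=0,
\end{equation}
and, for all $t\in\R$ and $\xi,\xi'\in H$,
\begin{equation}\label{system}
P(\xi,\xi')+k_t(A\xi,\xi')-k_t(\xi,A\xi')+R(K_t\xi,K_t\xi')=0 .
\end{equation}
These are linear equations whose coefficients are analytic functions of $q$ on the chart, and at each $q$ finitely many of them imply the rest. Consequently $\dim\K(q)$ is upper semicontinuous, and $\K(q)$ varies continuously on any set on which its dimension is constant. Moreover, the non-rigid points of the chart are those with $\dim\K(q)\geq3$. They form the common zero set of a family $\mathcal A$ of analytic functions, namely minors of the system.

\begin{lemma}\label{onerigid}
Every admissible submanifold $M$ contains a rigid differential.
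\end{lemma}

\begin{proof}
Replace $M$ by the open subset on which $\dim\K(q)$ attains its minimum over $M$. Then, if $q_j\to q$ in $M$, every element of $\K(q)$ is a limit of elements of $\K(q_j)$.

\smallskip
\emph{Step 1. We have $R=0$ for all $q\in M$ and $\Omega\in\K(q)$.} By Lemma \ref{twocyl}, applied to open subsets of $M$, the points with $E(q)=\R a$ are dense in $M$. It is enough to consider these points. Let $|\cdot|$ be the norm of $k_0$, and let $\kappa_t$ be the minimum of $k_t(\xi,\xi)$ over $\xi\in b^\perp$ with $|\xi|=1$. For each such $\xi$ the function $k_t(\xi,\xi)$ increases to infinity. By compactness, $\kappa_t\to\infty$ as $t\to\infty$.

Let $\eta\in a^\perp$. By \eqref{Kt} the vector $\xi_t=K_t^{-1}\eta$ lies in $b^\perp$, and
\[
\kappa_t|\xi_t|^2\leq k_t(\xi_t,\xi_t)=\la\xi_t,\eta\ra\leq C|\xi_t| .
\]
Hence the vectors $(\xi_t,\eta)\in\Lambda_t$ converge to $(0,\eta)$. Since $\Omega$ vanishes on every $\Lambda_t$, the form $R$ vanishes on $a^\perp$. As $H=a^\perp\oplus\R b$ and $R(b,\cdot)=0$, we get $R=0$.

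\smallskip
\emph{Step 2. We have $AE(q)\subset E(q)$ for all $q\in M$ and $\Omega\in\K(q)$.} Write $A=A_t^++A_t^-$, where $A_t^+$ is self-adjoint and $A_t^-$ is skew-adjoint with respect to $k_t$. Let $\|\cdot\|_t$ be the Hilbert--Schmidt norm defined by $k_t$. By Step 1, equation \eqref{system} reads
\[
2k_t(A_t^-\xi,\xi')=-P(\xi,\xi').
\]
Since $k_t\geq k_0$ for $t\geq0$, the norms $\|A_t^-\|_t$ are bounded for $t\geq0$. The number
\[
\tr A^2=\|A_t^+\|_t^2-\|A_t^-\|_t^2
\]
does not depend on $t$, so the norms $\|A_t^+\|_t$ are bounded too. Thus $k_t(A\xi,A\xi)\leq Ck_t(\xi,\xi)$ for all $t\geq0$, which proves the claim.

\smallskip
\emph{Step 3. The point $q$ given by Lemma \ref{twocyl} is rigid.} Let $\Omega\in\K(q)$ and $v\in H_0\setminus\{0\}$. Take $q_j$ and $v_j$ as in Lemma \ref{twocyl}, and forms $\Omega_j\in\K(q_j)$ that converge to $\Omega$. By Step 2 the corresponding operators $A_j$ preserve the planes $\Span\{a,v_j\}$, where $a=a(q)$. In the limit, $A$ preserves $\Span\{a,v\}$. By \eqref{kernel},
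\[
Av\in\Span\{a,v\}\cap b^\perp=\R v .
\]
Every non-zero vector of $H_0$ is thus an eigenvector, so $A$ is a scalar on $H_0$.

By \eqref{twoforms}, the operator of $\Omega_0$ is a non-zero scalar on $b^\perp$. The operator of $\Theta$ vanishes on $H_0$ and maps $b$ to a non-zero multiple of $b$. After subtracting a linear combination of these two forms from $\Omega$, we may assume that $AH_0=0$ and that $\zeta=Ab$ lies in $H_0$. Equation \eqref{system} with $\xi=b$ and $\xi'=\zeta$ gives $k_t(\zeta,\zeta)=-P(b,\zeta)$ for all $t$. Hence $\zeta\in E(q)\cap H_0=\{0\}$. So $A=0$, and then $P=0$ by \eqref{system}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{thin}]
Rigidity is an open condition on $\Q_0$, so the rigid pairs form an open set. The diagonal has dimension $N\leq2N-2$, and the other non-principal pairs form a thin set by (T1) and (T2). By Lemma \ref{diffeo} it remains to show that the non-rigid points of a connected period chart form a thin set.

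The zero set of a non-zero analytic function on a connected manifold is covered by countably many connected analytic hypersurfaces. Indeed, a zero of order $k$ is a regular zero of some partial derivative of order $k-1$. The chart itself is admissible, so by Lemma \ref{onerigid} some function in $\mathcal A$ is not identically zero. Hence the non-rigid points are covered by countably many connected analytic hypersurfaces $M$.

A hyperplane in $H\oplus H$ projects onto at least one of the two factors. Thus $a$ or $b$ is a submersion on a non-empty open subset of $M$. In the first case $M$ contains a rigid point by Lemma \ref{onerigid}. The second case is reduced to the first by the map $q\mapsto-q$. This map is $(a,b)\mapsto(-b,a)$ in periods, and it preserves rigidity because it only reverses the geodesics. In both cases some function in $\mathcal A$ does not vanish identically on $M$. So the non-rigid points of $M$ are covered by countably many hypersurfaces of $M$.
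\end{proof}

\subsection{The forms $\Xi_\rho$ and $\Xi_\tau$ are proportional on rigid pairs.}
From now on $U$ and $\rho$ are as in Theorem \ref{main}. The set
\[
\cD=\{(X,Y);\ [X,Y]\subset U\}
\]
is open in $\T\times\T$. It is connected, since each of its pairs can be moved along its segment to the diagonal of $U$.

Let $(X_0,Y_0)\in\cD$ be a principal pair, with the geodesic $\gamma_0$. Choose a neighborhood $\mathcal V\subset\G$ of $\gamma_0$, unit speed parametrizations that depend analytically on $\gamma\in\mathcal V$, and an open interval $I$, such that $X_0,Y_0\in\gamma_0(I)$ and $\gamma(I)\subset U$ for all $\gamma\in\mathcal V$. The map $(\gamma,s,t)\mapsto(\gamma(s),\gamma(t))$ identifies
\[
\cC_2=\{(\gamma,s,t)\in\mathcal V\times I^2;\ s<t\}
\]
with a neighborhood of $(X_0,Y_0)$ in $\cD$.

\begin{lemma}\label{descent}
There is a closed $2$-form $\Omega$ on $\mathcal V$, with distributional coefficients, such that $\Xi_\rho=\Gamma^*\Omega$ on $\cC_2$. For every $s\in I$, the restriction of $\Omega$ to the subbundle $L_s\subset T\mathcal V$ is zero.
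\end{lemma}

\begin{proof}
Let $\cC_3=\{(\gamma,t_1,t_2,t_3)\in\mathcal V\times I^3;\ t_1<t_2<t_3\}$, and write $X_i=\gamma(t_i)$. The maps $p_{ij}=(X_i,X_j):\cC_3\to\cC_2$, $i<j$, are surjective submersions. Thus distributions can be pulled back by them, and the pull-back is injective.

Let $\chi\geq0$ be a smooth density on $\cC_3$ with a small compact support, on which $X_1$ stays in one coordinate chart of $U$. For a coordinate vector $e$ and small $\varepsilon\in\R$, put
\[
h(\varepsilon)=\int_{\cC_3}\big(\rho(X_1+\varepsilon e,X_2)+\rho(X_2,X_3)-\rho(X_1+\varepsilon e,X_3)\big)\chi .
\]
The push-forwards of $\chi$ by $p_{12}$ and $p_{13}$ are smooth compactly supported densities on $U\times U$. Moving the translation by $\varepsilon e$ onto these densities shows that $h$ is smooth. By \eqref{triangle} we have $h\geq0$, and by \eqref{additive} we have $h(0)=0$. Hence $h'(0)=0$. Such densities $\chi$ span all test densities, so
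\[
p_{12}^*\,d_1\rho=p_{13}^*\,d_1\rho .
\]
Varying $X_3$ instead of $X_1$ gives $p_{23}^*\,d_2\rho=p_{13}^*\,d_2\rho$. Since $\Xi_\rho=dd_2\rho=-dd_1\rho$, we obtain
\[
p_{12}^*\Xi_\rho=p_{13}^*\Xi_\rho=p_{23}^*\Xi_\rho .
\]
The contraction of the middle form with $\p/\p t_2$ is zero. Comparing with the other two forms, we see that the contractions of $\Xi_\rho$ with $\p/\p t$ and $\p/\p s$ vanish on $\cC_2$. As $\Xi_\rho$ is closed, its coefficients do not depend on $s$ and $t$. Thus $\Xi_\rho=\Gamma^*\Omega$ with $\Omega$ closed.

By \eqref{Xi}, $\Xi_\rho$ vanishes on pairs of vector fields tangent to the second factor of $U\times U$. By \eqref{dGamma}, $\Omega(\ell,\ell')=0$ as a distribution in $(\gamma,s)$, for all smooth sections $\ell(\gamma,s),\ell'(\gamma,s)$ of $L_s$. This distribution is a smooth function of $s$ with values in the distributions on $\mathcal V$, so it vanishes for each $s\in I$.
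\end{proof}

\begin{proposition}\label{proportional}
There is a constant $c\in\R$ such that $\Xi_\rho=c\,\Xi_\tau$ on the set of rigid pairs in $\cD$.
\end{proposition}

\begin{proof}
Suppose that the geodesic $\gamma_0$ above is rigid. There are $s_1,\dots,s_k\in I$ such that the restriction map
\[
\textstyle\bigwedge^2T^*\mathcal V\to\bigoplus_{i=1}^k\bigwedge^2L_{s_i}^*
\]
has a two-dimensional kernel at $\gamma_0$. Its kernel contains $\Omega_0$ and $\Theta$ everywhere. After shrinking $\mathcal V$, the map therefore has constant rank and its kernel is spanned by these two forms. By Lemma \ref{descent}, $\Omega=u\Omega_0+v\Theta$ for some distributions $u$ and $v$. Lemma \ref{forms} now shows that $\Xi_\rho=c\,\Xi_\tau$ near $(X_0,Y_0)$ for a constant $c$. Since $\Xi_\tau$ vanishes nowhere on $\cP$, this defines a locally constant function $c$ on the set of rigid pairs in $\cD$.

A closed thin set is nowhere dense and does not disconnect any coordinate ball, because almost every line with a given direction misses it. Hence it does not disconnect a connected manifold. By Proposition \ref{thin} the set of rigid pairs in $\cD$ is connected, and $c$ is constant.
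\end{proof}

\subsection{The non-rigid pairs are removable.}
As $\rho$ is only continuous, we still have to exclude that $\Xi_\rho-c\,\Xi_\tau$ is a non-zero distribution supported on the non-rigid pairs.

\begin{lemma}\label{removable}
Let $B\subset\R^N$ be an open ball and let $\Sigma\subset B\times B$ be relatively closed and thin. Suppose that $\sigma:B\times B\to\R$ is continuous and that $d_1d_2\sigma=0$ outside $\Sigma$. Then
\begin{equation}\label{rectangle}
\sigma(X,Y)-\sigma(X',Y)-\sigma(X,Y')+\sigma(X',Y')=0
\end{equation}
for all $X,X',Y,Y'\in B$.
\end{lemma}

\begin{proof}
By mollification, \eqref{rectangle} holds in every product of balls that does not meet $\Sigma$. In general we may assume that $e=X'-X$ and $e'=Y'-Y$ are non-zero. Consider the $2$-planes in $\R^{2N}$ that are parallel to $(e,0)$ and $(0,e')$. They are the fibers of a linear map onto $\R^{2N-2}$. We apply Sard's theorem to the compositions of this map with the maps whose images cover $\Sigma$. It shows that almost every such plane meets $\Sigma$ in a countable set. By continuity it is enough to prove \eqref{rectangle} in these planes.

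Such a plane meets $B\times B$ in an open rectangle. For a closed subrectangle $\mathsf R$ with parallel sides, let $\delta(\mathsf R)$ be the alternating sum of the values of $\sigma$ at its vertices. It is additive under subdivision. Let $\Sigma'$ be the set of points of the open rectangle that have no neighborhood in which $\delta$ vanishes identically. Then $\delta(\mathsf R)=0$ whenever $\mathsf R\cap\Sigma'=\emptyset$.

The set $\Sigma'\subset\Sigma$ is relatively closed and countable. If it is not empty, it has an isolated point $p$. Let $\mathsf R$ be a rectangle that contains no other point of $\Sigma'$. Removing a narrow strip around $p$ from $\mathsf R$ leaves at most two rectangles, on which $\delta$ vanishes. By the continuity of $\sigma$, the value of $\delta$ on the strip tends to zero with its width. Thus $\delta(\mathsf R)=0$, which contradicts $p\in\Sigma'$. So $\Sigma'$ is empty and $\delta=0$.
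\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c$ be given by Proposition \ref{proportional}, and put $\sigma=\rho-c\tau$. Every point $O\in U$ lies in a coordinate ball $B$ with $B\times B\subset\cD$. By Propositions \ref{thin} and \ref{proportional}, Lemma \ref{removable} applies to $\sigma$ on $B\times B$. By \eqref{additive}, $\sigma$ vanishes on the diagonal. Let $f=\sigma(O,\cdot)$. Taking $X'=O$ and $Y'=X$ in \eqref{rectangle}, we get $\sigma(X,Y)=f(Y)-f(X)$ on $B\times B$. Moreover, $2c\,\tau(X,Y)=\rho(X,Y)+\rho(Y,X)\geq\rho(X,X)=0$ on $B\times B$, so $c\geq0$. This proves (i).

Two such functions $f$ differ by a locally constant function on their common domain. If $U$ is simply connected, they can therefore be patched into one function on $U$. If $\rho$ is symmetric, they are constant. Claims (ii) and (iii) follow by dividing $[X,Y]$ into short segments and using \eqref{additive}.
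\end{proof}

\begin{proof}[Proof of Corollary \ref{finsler}]
The distance function $\rho$ of $F$ is a projective distance on a neighborhood of each point, so it has locally the form \eqref{answer}. In coordinates, $\rho(X,X+tV)/t\to F(V)$ as $t\to0^+$, and likewise for $\tau$. Thus $f$ has the one-sided directional derivatives $F(V)-c\|V\|_\T$. These are continuous on $TU$, so $f$ is of class $C^1$ and $F=c\|\cdot\|_\T+df$ locally. The identity $F(V)+F(-V)=2c\|V\|_\T$ shows that $c$ is positive and is the same on all of $U$.
\end{proof}

\section{Application to maps that preserve geodesics}\label{sec:app}

\subsection{Maps into an arbitrary metric space}
Theorem \ref{main} gives a rigidity statement in which nothing is assumed about the target.

\begin{proposition}\label{homothety}
Let $U\subset\T$ be connected and open, $m\geq2$, and let $\varphi$ be a continuous map from $U$ to a metric space $(\mathcal M,d_{\mathcal M})$. Suppose that $\varphi$ preserves betweenness, that is,
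\[
d_{\mathcal M}(\varphi X,\varphi Z)=d_{\mathcal M}(\varphi X,\varphi Y)+d_{\mathcal M}(\varphi Y,\varphi Z)
\]
whenever $Y\in[X,Z]\subset U$. Then there is $c\geq0$ such that $d_{\mathcal M}(\varphi X,\varphi Y)=c\,\tau(X,Y)$ whenever $[X,Y]\subset U$.
\end{proposition}

\begin{proof}
The function $d_{\mathcal M}(\varphi X,\varphi Y)$ is a symmetric projective distance on $U$.
\end{proof}

For example, the case $\mathcal M=\R$ shows that a continuous function on $U$ that is monotone on every segment is constant.

\subsection{Maps between Teichm\"uller spaces}
When the target is a Teichm\"uller space, we obtain a local form of the theorem of Tan \cite{Tan} with no hypothesis on boundary values. We use two further standard facts.

\smallskip
(T5) The initial velocity of $t\mapsto\pi(g_tq)$ defines a homeomorphism from the differentials of norm one onto the unit tangent bundle of $\T$. The $SL(2,\R)$-orbit of $q$ projects onto the Teichm\"uller disc, a totally geodesic complex curve of constant curvature $-4$ that contains this geodesic. See \cite{Gar,FM}.

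\smallskip
(T6) Let $X$ and $X'$ be Riemann surfaces of finite type, each with $2g+n\geq5$. If there is a surjective complex linear isometry $Q(X')\to Q(X)$, then $X$ and $X'$ are conformally equivalent \cite{EM}. The only other types with $m\geq2$ are $(2,0)$ and $(1,2)$. Their Teichm\"uller spaces are biholomorphically isometric to those of the types $(0,6)$ and $(0,5)$.

\begin{proposition}\label{royden}
Let $\T$ and $\T'$ be Teichm\"uller spaces of the same complex dimension $m\geq2$, and let $U\subset\T$ be non-empty, connected and open. Suppose that $\varphi:U\to\T'$ is continuous and injective and maps every segment in $U$ into a geodesic line. Then $\varphi$ is the restriction of an isometry of $\T$ onto $\T'$.
\end{proposition}

\begin{proof}
We mark the objects of $\T'$ with a prime. By invariance of domain, $\varphi$ is a homeomorphism onto an open set. It is monotone on segments, so it preserves betweenness. By Proposition \ref{homothety} there is $c>0$ such that $\varphi$ multiplies all distances by $c$ on every sufficiently small ball $B\subset U$.

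\smallskip
\emph{Step 1. The map $\varphi$ is an analytic diffeomorphism onto its image.} We use distance functions as coordinates, with reference points that are generic in both spaces at once, as Lassas and Saksala \cite{LS} do with distance differences. Fix $X\in B$. By (T1) and (T2), the points $Z\in B$ for which both $(X,Z)$ and $(\varphi X,\varphi Z)$ are principal form a dense open set. Suppose that $V\in T_X\T$ is annihilated by $d_1\tau(X,Z)$ for all these $Z$. Then $\Xi_\tau((V,0),\cdot)=0$. Since $\Omega_0$ is non-degenerate, Lemma \ref{forms} shows that $d\Gamma(V,0)=0$, that is, $V$ is tangent to $[X,Z]$. But $d_1\tau$ is non-zero in that direction, so $V=0$.

Hence there are such points $Z_1,\dots,Z_N$ for which the functions $\tau(\cdot,Z_i)$ are analytic coordinates near $X$. Their compositions with $\varphi^{-1}$ are the functions $c^{-1}\tau'(\cdot,\varphi Z_i)$, which are analytic near $\varphi X$. Thus $\varphi^{-1}$ is analytic, and by symmetry so is $\varphi$.

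\smallskip
\emph{Step 2. The map $\varphi$ is holomorphic or anti-holomorphic.} Let $(X,Z)\in B\times B$ be a rigid pair whose image is principal, and let $\gamma$ be its geodesic. Such pairs are dense in $B\times B$. Near $(X,Z)$ the diffeomorphism $\varphi\times\varphi$ maps the fibers of $\Gamma$ into those of $\Gamma'$. So it induces a local diffeomorphism $\psi$ from $\G$ to $\G'$, and $\psi^*\Omega_0'=c\,\Omega_0$ by Lemma \ref{forms}. By \eqref{dGamma}, $\psi^*\Theta'$ vanishes on $L_s$ for all $s$ in an interval. At $\gamma$ it is therefore a form $u\Omega_0+v\Theta$ of rank two. Its restriction to $W$ is $u\Omega_0|_W$, and $\Omega_0|_W$ has rank $4m-4\geq4$, so $u=0$. Comparing the kernels, we get $d\psi(W)=W'$. Taking symplectic complements, we get $d\psi(\Pi)=\Pi'$.

The plane $\Pi$ is the image in $T_\gamma\G$ of the tangent space of the $SL(2,\R)$-orbit. The space $\{V\in T_X\T;\ d\Gamma(V,0)\in\Pi\}$ is two-dimensional by \eqref{dGamma}, and so it is the tangent plane of the Teichm\"uller disc. This is the complex line spanned by the velocity $V_0$ of $\gamma$ at $X$. Thus $d\varphi_X$ maps this complex line onto a complex line. As it multiplies norms by $c$, we have $d\varphi(iV_0)=\pm i\,d\varphi(V_0)$. By density and (T5) this holds for all non-zero tangent vectors of $U$. These form a connected set, so the sign is constant.

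\smallskip
\emph{Step 3. Conclusion.} The map $\varphi$ preserves geodesics and complex tangent lines. Hence it maps a neighborhood of $X$ in a Teichm\"uller disc homothetically onto a neighborhood of $\varphi X$ in a Teichm\"uller disc. Both have curvature $-4$, so $c=1$.

After composing with the isometry induced by an orientation reversing homeomorphism of the surface, we may assume that $\varphi$ is holomorphic. By (T6) we may also assume that both types satisfy $2g+n\geq5$. For each $X\in U$ the adjoint of $d\varphi_X$ is a complex linear isometry $Q(\varphi X)\to Q(X)$. By (T6) the two types coincide, and $\varphi X=h_X\cdot X$ for some mapping class $h_X$. There are only countably many mapping classes. By Baire's theorem $\varphi$ agrees with one of them on a non-empty open set, and by the identity theorem on all of $U$.
\end{proof}

\section*{Appendix A: Necessity of the assumptions}

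\noindent\textbf{Example A1.} Let $m=1$. Then $(\T,\tau)$ is a hyperbolic plane. In the Klein model its geodesics are the chords of the unit disc, so the Euclidean distance of the disc is a symmetric projective distance. It is not a multiple of $\tau$ on any open set. In the proof above it is Lemma \ref{forms}(ii) that fails, since $\dim\G=2$ and every $2$-form on $\G$ is closed.

\medskip
\noindent\textbf{Example A2.} The triangle inequality \eqref{triangle} cannot be omitted. Let $w$ be a positive non-constant continuous function on $\T$, and let $\rho(X,Y)$ be the integral of $w$ over $[X,Y]$ with respect to arc length. Then $\rho$ is continuous and symmetric and satisfies \eqref{additive}, but it is not a multiple of $\tau$.

\end{document}
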